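\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathcal D}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\asdim}{asdim}

\title{Commuting Borel Functions, Amenability, and Borel Boundedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the equivalence relation generated by countably many commuting countable-to-one Borel functions, with no assumption of freeness or of the existence of marker sets. We construct a sequence of Borel maps, each preserving the classes, which eventually send every finite subset of a class to at most four points. It follows that the relation is hyperfinite if and only if it is Borel bounded. More generally, every amenable Borel bounded countable Borel equivalence relation is hyperfinite. The main tool is a Hardy inequality for Borel Markov kernels. For $n$ functions we also show that the Borel asymptotic dimension of the free part is either $n$ or infinite, and we prove hyperfiniteness when all but one of the functions are bounded-to-one.
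\end{abstract}
\maketitle

\section{Introduction}

A basic problem of descriptive set theory is to decide which countable Borel equivalence relations are hyperfinite, and relations generated by commuting functions are a natural test case. Let $\{f_i\}_{i\in I}$ be a countable family of commuting Borel functions on a standard Borel space $X$. Joining each $x$ to the points $f_i(x)\ne x$ gives a Borel graph $G_{\{f_i\}}$, with connectedness relation $E_{\{f_i\}}$. It is open whether $E_{\{f_i\}}$ is hyperfinite whenever the functions are countable-to-one. The following is known:
\begin{itemize}
\item The answer is positive for one function \cite{DJK}, for bijections \cite{GJ}, and, by a theorem of Shinko--Weilacher--Yu \cite{SWY}, for bounded-to-one functions.
\item For $n$ bounded-to-one functions the Borel asymptotic dimension is at most $n$ \cite{WYZ}.
\item If uncountable fibers are allowed, the relation need not be hypersmooth \cite{Wang,BILV}.
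\end{itemize}

General countable-to-one functions $f_1,\dots,f_n$ were treated by Gao--Hu--Zou \cite{GHZ}. They work on the free part $F(X)$ and assume that for some $C$ and all $r$ there is a Borel $r$-forward-independent hitting set with syndeticity $Cr$. From this they obtain marker decompositions, the bound $2^n-1$ for the strong Borel asymptotic dimension, and hyperfiniteness on $F(X)$. Their hypothesis is not necessary for hyperfiniteness: it already fails for the shift on $[\N]^\N$.

Our main theorem needs neither marker sets, nor freeness, nor finiteness of the family. Following Boykin--Jackson \cite{BJ}, call $E$ \emph{Borel bounded} if for every Borel $\xi\colon X\to\N^\N$ there is a Borel $\psi\colon X\to\N^\N$ such that $\xi(x)\le^*\psi(x)$ for all $x$, and $\psi(x)=^*\psi(y)$ whenever $xEy$. Here $\le^*$ and $=^*$ allow finitely many exceptions.

\begin{theorem}\label{thm:main}
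Let $\{f_i\}_{i\in I}$ be a countable family of commuting countable-to-one Borel functions on a standard Borel space $X$, and let $E=E_{\{f_i\}}$.
\begin{enumerate}
\item There are Borel maps $s_j\colon X\to X$, $j\in\N$, with $s_j(x)Ex$, such that every finite subset $B$ of an $E$-class satisfies $|s_j(B)|\le4$ for all large $j$.
\item $E$ is hyperfinite if and only if it is Borel bounded.
\end{enumerate}
\end{theorem}

Hyperfiniteness is equivalent to statement (1) with $1$ in place of $4$. We do not prove that statement, so the general problem remains open. However, to our knowledge no countable Borel equivalence relation has been shown in ZFC to fail Borel boundedness; Martin's conjecture implies that Turing equivalence fails it \cite{Thomas}. By (2), a counterexample for commuting functions, such as those sought in \cite{BILV}, would have to provide one.

The proof uses commutativity only through amenability. Part (1) holds equally for Borel actions of countable amenable groups, and part (2) is a case of the following characterization.

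\begin{theorem}\label{thm:amenable}
A countable Borel equivalence relation is hyperfinite if and only if it is amenable and Borel bounded.
\end{theorem}

Naryshkin--Vaccaro \cite{NV} proved this for treeable relations. Theorem~\ref{thm:amenable} reduces Weiss's question, whether Borel actions of countable amenable groups are hyperfinite, to the Borel boundedness of these actions.

Next we give the sharp form of the dimension theorem of \cite{GHZ}. The linear bound on the syndeticity can be dropped, the resulting condition is necessary, and $2^n-1$ can be replaced by the exact value $n$. We write $f^a=f_1^{a_1}\cdots f_n^{a_n}$ for $a\in\N^n$, and $v^+,v^-\in\N^n$ for the positive and negative parts of $v\in\Z^n$.

\begin{theorem}\label{thm:dim}
Let $f_1,\dots,f_n$ be commuting countable-to-one Borel functions on a standard Borel space $X$ with $F(X)\neq\varnothing$, and let $\rho$ be the graph metric on $F(X)$. The following are equivalent:
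\begin{enumerate}[label={\rm(\roman*)}]
\item $\asdim_B(F(X),\rho)<\infty$.
\item For each $r$ there is a Borel $r$-forward-independent hitting set with finite syndeticity.
\item For each $r$ there is a Borel $r$-forward-independent hitting set with syndeticity $2nr$.
\item For each $v\in\Z^n\setminus\{0\}$ there is a Borel map $c$ on $F(X)$ with finite range such that $c(f^{v^+}x)\ne c(f^{v^-}x)$ for all $x$.
\item $\asdim_B(F(X),\rho)=\asdim_B^*(F(X),\rho)=n$.
\end{enumerate}
\end{theorem}

For $n=1$ see \cite{GH,GHZ}. An equivalence between finite colorings and marker sets for $\N^n$-shifts was obtained by Schneider \cite{Sch}. Our last result gives hyperfiniteness outright in a case where these conditions may fail. It contains both the case of one function and the case of finitely many bounded-to-one functions.

\begin{theorem}\label{thm:one}
Let $f_1,\dots,f_n$ be commuting Borel functions on a standard Borel space. If $f_1$ is countable-to-one and $f_2,\dots,f_n$ are bounded-to-one, then $E_{f_1,\dots,f_n}$ is hyperfinite.
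\end{theorem}

The idea behind Theorem~\ref{thm:main} is as follows. We maintain positive weights on the pairs in $E$, forming an operator of norm at most $1$ on each class. At each step we assign to every point a probability measure with at most four atoms, and we increase the weight of each pair according to the distance between its two measures. A Hardy inequality lets us choose the measures so that the norm barely grows. Since no weight can exceed $1$, the distances tend to $0$ for every pair.

\medskip
\noindent\textbf{Organization.}
Section~2 fixes notation and lists the results we quote. Section~3 proves the Hardy inequality, and Section~4 deduces Theorems~\ref{thm:main} and~\ref{thm:amenable}. Section~5, which is independent of Sections~3 and~4, proves Theorems~\ref{thm:dim} and~\ref{thm:one}.

\section{Preliminaries}

\subsection{Countable Borel equivalence relations}
Let $E$ be a countable Borel equivalence relation on $X$. We fix a Borel linear order on $X$ and, by the Feldman--Moore theorem, Borel involutions $g_0,g_1,\dots$ whose graphs have union $E$. In particular, sums and quantifiers over an $E$-class preserve Borelness.

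\begin{lemma}\label{lem:facts}\
\begin{enumerate}[label={\rm(\alph*)}]
\item \cite[Lemma 7.3]{KM} Every Borel family of nonempty finite subsets of $E$-classes has a Borel maximal pairwise disjoint subfamily.
\item \cite[Theorem 5.1]{DJK} If $E$ is an increasing union of smooth Borel equivalence relations, then it is hyperfinite.
\item \cite[Proposition 1.3]{JKL} $E$ is hyperfinite if it has a hyperfinite subrelation of finite index, or if its restriction to a Borel set meeting every class is hyperfinite.
\item \cite{BJ} Hyperfinite relations are Borel bounded. If $E$ is Borel bounded and is an increasing union of hyperfinite relations, then it is hyperfinite.
\end{enumerate}
\end{lemma}

\begin{definition}
A \emph{kernel} on $E$ is a Borel map $p\colon E\to[0,1]$ such that each $p_x=p(x,\cdot)$ is a probability measure on $[x]_E$. We set $p=0$ outside $E$. The kernel is \emph{sparse} if $|\supp p_x|\le4$ for all $x$.

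The relation $E$ is \emph{amenable} \cite{JKL} if there are kernels $\lambda^j$ with $\|\lambda^j_x-\lambda^j_y\|_1\to0$ whenever $xEy$. It is \emph{summably amenable} if they can be chosen with $\sum_j\|\lambda^j_x-\lambda^j_y\|_1<\infty$ whenever $xEy$.
\end{definition}

A set used as an argument of a function indicates summation; for example, $p(x,S)=\sum_{y\in S}p(x,y)$.

\subsection{Commuting functions and Borel asymptotic dimension}
For commuting $f_1,\dots,f_n$, the graph distance $\rho(x,y)$ is the least value of $\|a\|_1+\|b\|_1$ with $f^ax=f^by$. The \emph{free part} $F(X)$ is the invariant Borel set of all $x$ for which $a\mapsto f^ax$ is injective. On $F(X)$, setting $\pi(x,y)=a-b$ when $f^ax=f^by$ defines a Borel cocycle into $\Z^n$, with $\|\pi(x,y)\|_1\le\rho(x,y)$. We write $\one=(1,\dots,1)$.

The next notions are those of \cite{GHZ}. A set $H\subseteq F(X)$ is \emph{hitting} if every $x\in F(X)$ has an image $f^ax\in H$. It has \emph{syndeticity} $M$ if one can always take $\|a\|_1\le M$. It is \emph{$r$-forward-independent} if $f^{v^+}x\ne f^{v^-}y$ for all distinct $x,y\in H$ and all $v$ with $\|v\|_\infty\le r$.

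For a Borel graph with graph metric $\rho$, the \emph{Borel asymptotic dimension} $\asdim_B$ is the least $m$ with the following property: for each $r$ there is a Borel equivalence relation $E_r$, with classes of uniformly bounded diameter, such that each ball of radius $r$ meets at most $m+1$ classes. The \emph{strong} dimension $\asdim^*_B$ requires in addition that $E_r$ be smooth.

\begin{lemma}[{\cite[Theorem 1.10]{CJMST}}]\label{lem:union}
The union of an increasing sequence of locally finite Borel graphs, each of finite Borel asymptotic dimension, has a hyperfinite connectedness relation.
\end{lemma}

\section{A Hardy Inequality}

In this section $E$ is an arbitrary countable Borel equivalence relation. A \emph{test function} is a finitely supported $\ph\colon X\to[0,\infty)$. Put $\mu_\ph(h)=\sum_x\ph(x)^2h(x)$ and $\|\ph\|^2=\mu_\ph(1)$. For a kernel $p$, let $\hat p(x,y)=\sqrt{p(x,y)p(y,x)}$ and
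$$
\D_p(\ph)=\frac12\sum_{x,y}\Bigl(\ph(x)\sqrt{p(x,y)}-\ph(y)\sqrt{p(y,x)}\Bigr)^2=\|\ph\|^2-\langle\hat p\ph,\ph\rangle .
$$
We regard functions on $E$ as matrices acting on $\ell^2(X)$, with counting measure. The norm of a symmetric matrix with nonnegative entries is the supremum of its quadratic form over test functions of norm $1$. In particular $\|\hat p\|\le1$.

\begin{theorem}\label{thm:hardy}
There is an absolute constant $C\ge1$ such that for every kernel $p$ and every $\eps>0$ there is a sparse kernel $u$ satisfying, for all test functions $\ph$,
$$
\sum_{x,y}\ph(x)^2p(x,y)\,\|u_x-u_y\|_1^2\le C\,\D_p(\ph)+\eps\|\ph\|^2 .
$$
\end{theorem}

The statement is modeled on the stability inequality for harmonic maps into spheres \cite{SU}. The averaging over centers in Lemma~\ref{lem:deform} is in the spirit of the projection arguments of Federer--Fleming and Hardt--Lin \cite{HL}.

We will often use the following estimate. If $F$ is bounded and antisymmetric on $E$, then
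\begin{equation}\label{eq:parts}
\sum_{x,y}\ph(x)^2p(x,y)F(x,y)\le\Bigl(2\D_p(\ph)\sum_{x,y}\ph(x)^2p(x,y)F(x,y)^2\Bigr)^{1/2}.
\end{equation}
Indeed, with $a_{xy}=\ph(x)\sqrt{p(x,y)}$, the left side equals $\frac12\sum(a_{xy}-a_{yx})(a_{xy}+a_{yx})F(x,y)$, and the Cauchy--Schwarz inequality applies.

\subsection{Labelings with small boundary}
Let $\Omega$ be a nonempty finite set. A \emph{labeling} is a Borel map $\ell(x)=(z(x),\omega(x))\in[x]_E\times\Omega$.

\begin{lemma}\label{lem:label}
Let $q$ be a kernel, let $0<\theta<1$, and let $b\colon X\times\Omega\to[0,1]$ be Borel, with the average of $b(x,\cdot)$ over $\Omega$ at most $\theta$ for each $x$. Then there is a labeling $\ell$ whose \emph{cost}
$$
c(x)=b(x,\omega(x))+q\bigl(x,\{y:\ell(y)\neq\ell(x)\}\bigr)
$$
satisfies $\mu_\ph(c)\le4\theta\|\ph\|^2+72\,\theta^{-3}\D_q(\ph)$ for all test functions $\ph$.
\end{lemma}

\begin{proof}
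We describe how to improve a given labeling $\ell$ with cost $c$. Call a nonempty finite subset $S$ of a class a \emph{patch} if there are $\omega_S\in\Omega$ and an antisymmetric $F_S\colon S^2\to[-2,2]$ such that
\begin{equation}\label{eq:patch}
b(x,\omega_S)+2q(x,X\setminus S)+\theta\le c(x)+\sum_{y\in S}q(x,y)F_S(x,y)\qquad(x\in S).
\end{equation}
By compactness, the existence of $F_S$ is a closed condition on finitely many real parameters. So the patches form a Borel family, and $\omega_S$ can be chosen in a Borel way. Take a Borel maximal disjoint family of patches, with union $W$. Give all points of each patch $S$ in this family the label $(\min S,\omega_S)$, and keep $\ell$ outside $W$. Let $c'$ be the new cost.

Fix a test function $\ph$ and put $\eta=\sqrt{2\D_q(\ph)}\,\|\ph\|$. Let $F$ equal $F_S$ on $S^2$ for each chosen $S$, and let $F(x,y)=1_W(y)-1_W(x)$ on all other pairs. We have $c'(x)\le b(x,\omega_S)+q(x,X\setminus S)$ for $x\in S$, and $c'(x)\le c(x)+q(x,W)$ for $x\notin W$. In both cases
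$$c'(x)\le c(x)-\theta1_W(x)+\sum_yq(x,y)F(x,y).$$
Hence \eqref{eq:parts} gives
\begin{equation}\label{eq:gain}
\mu_\ph(c')\le\mu_\ph(c)-\theta\mu_\ph(1_W)+2\eta .
\end{equation}

\begin{claim}\label{cl:max}
$\mu_\ph(c)\le2\theta\|\ph\|^2+2\eta+4\mu_\ph(1_W)$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $m=\ph^2$, and put
$$\nu(x,y)=\min\{m(x)q(x,y),\,m(y)q(y,x)\},\qquad d(x)=m(x)-\nu(x,X)\ge0.$$
Applying \eqref{eq:parts} to the sign of $m(x)q(x,y)-m(y)q(y,x)$ gives $d(X)\le\eta$. Choose $\omega\in\Omega$ with $\mu_\ph(b(\cdot,\omega))\le\theta\|\ph\|^2$. Let $U=\supp\ph\setminus W$, and define
$$
g(x)=m(x)\bigl(c(x)-b(x,\omega)-\theta\bigr)-2d(x),\qquad J(S)=g(S)-2\nu(S,X\setminus S).
$$

Suppose that $J(U)>0$. Since $J$ is additive over distinct classes, there is a nonempty $S\subseteq U$ within one class such that $J(S)\ge J(S\setminus T)$ for all $T\subseteq S$. With $h(x)=2\nu(x,X\setminus S)-g(x)$, this says that
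$$h(T)\le2\nu(T,S\setminus T)\qquad(T\subseteq S).$$
By the max-flow min-cut theorem, in the form given by Gale \cite{Gale}, these inequalities yield an antisymmetric $F_S\colon S^2\to[-2,2]$ with $\sum_{y\in S}\nu(x,y)F_S(x,y)\ge h(x)$ for all $x\in S$. Replacing $\nu(x,y)$ by $m(x)q(x,y)$, for all $y\in X$, costs at most $2d(x)$. Thus
$$
m(x)\Bigl(\sum_{y\in S}q(x,y)F_S(x,y)-2q(x,X\setminus S)\Bigr)\ge-g(x)-2d(x)=m(x)\bigl(b(x,\omega)+\theta-c(x)\bigr).
$$
So $S$ is a patch disjoint from $W$, contrary to maximality.

Therefore $g(U)\le2\nu(U,X\setminus U)=2\nu(U,W)\le2\mu_\ph(1_W)$. This gives $\mu_\ph(c1_U)\le2\theta\|\ph\|^2+2\eta+2\mu_\ph(1_W)$, and the claim follows because $c\le2$ on $W$.
\end{proof}

By \eqref{eq:gain} and Claim~\ref{cl:max},
$$\mu_\ph(c')-2\theta\|\ph\|^2\le(1-\theta/4)\bigl(\mu_\ph(c)-2\theta\|\ph\|^2\bigr)+3\eta.$$
The improvement does not depend on $\ph$. Start with any labeling and improve it $j$ times, where $2(1-\theta/4)^j\le\theta$. The final cost satisfies
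$\mu_\ph(c)\le3\theta\|\ph\|^2+12\eta/\theta\le4\theta\|\ph\|^2+72\,\theta^{-3}\D_q(\ph)$.
\end{proof}

\subsection{Deformations of sparse measures}
Theorem~\ref{thm:hardy} is trivial for finite $X$, so assume that $X$ is infinite. Let $\mathcal P$ be the space of probability measures supported on at most four points of $X$.

\begin{lemma}\label{lem:deform}
There is an absolute $c_0>0$ such that for each integer $N\ge2$ there are a finite set $\Omega$ with $|\Omega|\ge c_0N^3$ and Borel maps $H_{z,\omega}\colon\mathcal P\times[1,N]\to\mathcal P$, depending in a Borel way on $(z,\omega)\in X\times\Omega$, with the following properties.
\begin{enumerate}[label={\rm(\alph*)}]
\item $H_{z,\omega}(u,1)=u$, and $H_{z,\omega}(u,\kappa)$ is supported in $\supp u\cup\{z\}$.
\item $\|H_{z,\omega}(u,\kappa)-H_{z,\omega}(u',\kappa')\|_1\le72N\|u-u'\|_1+4|\kappa-\kappa'|$.
\item Each $u$ has at most one \emph{exceptional} $\omega$, determined by $u$ in a Borel way. For all other $\omega$ and all $z$ we have $H_{z,\omega}(u,N)=\delta_z$.
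\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega$ be a maximal subset of $\{\omega\in[\frac18,1]^4:\sum_i\omega_i=1\}$ with mutual $\ell^1$-distances at least $8/N$. The ambient set is a three-dimensional simplex, so $|\Omega|\ge c_0N^3$.

Fix $z$ and $\omega$. For a four-element set $S$, let $\omega^S$ give the masses $\omega_1,\dots,\omega_4$ to the points of $S$ in increasing order. For a nonnegative measure $v$ on $S$ of total mass $t$, put
$$
\Gamma(v)=\begin{cases}v+(1-t)\omega^S,&t\le1,\\(2/t-1)v+(t-1)\delta_z,&1\le t\le2,\\ \delta_z,&t\ge2.\end{cases}
$$
This map is continuous, and differentiating each piece shows that it is $4$-Lipschitz. For $u\in\mathcal P$ supported in $S$, define
$$
\alpha(u)=\min_{s\in S}\frac{u(s)}{\omega^S(s)},\qquad v(u)=u-\alpha(u)\omega^S,\qquad H_{z,\omega}(u,\kappa)=\Gamma(\kappa v(u)).
$$
If $\supp u\ne S$, then $v(u)=u$ and the value does not depend on the choice of $S$. The measure $v(u)$ has at most three atoms, so the value lies in $\mathcal P$, and (a) holds.

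On measures supported in a fixed $S$, the map $\alpha$ is $8$-Lipschitz and $v$ is $9$-Lipschitz. So there $H_{z,\omega}$ is $36N$-Lipschitz in $u$ and $4$-Lipschitz in $\kappa$. Now let $u,u'\in\mathcal P$ be arbitrary. If their supports are disjoint, (b) is trivial. Otherwise let $u''$ be the normalization of $\min\{u,u'\}$. It is supported in both supports and lies within $\|u-u'\|_1$ of both measures. Passing through $u''$ gives (b).

Call $\omega$ exceptional for $u$ if $1-\alpha(u)<2/N$. In that case $S=\supp u$ and $\|u-\omega^S\|_1<4/N$, which holds for at most one $\omega$. Otherwise $Nv(u)$ has mass at least $2$. This proves (c).
\end{proof}

\subsection{Proof of the inequality}
Put $M=72N$ and $\theta=2/|\Omega|$. Since $M^2\theta=O(1/N)$, we can fix $N$ with $64M^2\theta\le\frac14$. This is the step that uses four atoms. Let $\tau=1/(32M^2)$. All these constants are absolute.

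\begin{proof}[Proof of Theorem~\ref{thm:hardy}]
For a sparse kernel $u$, let $V_u(x)=\sum_yp(x,y)\|u_x-u_y\|_1^2\le4$. We construct a sparse kernel $u'$ such that, for an absolute $C_1$ and all $\ph$,
\begin{equation}\label{eq:contract}
\mu_\ph(V_{u'})\le\tfrac12\mu_\ph(V_u+\eps)+C_1\D_p(\ph).
\end{equation}
This suffices. Indeed, $j$ iterations starting from $u_x=\delta_x$ give a sparse kernel $u$ with $\mu_\ph(V_u)\le(2^{2-j}+\eps)\|\ph\|^2+2C_1\D_p(\ph)$, and $j$ and $\eps$ are arbitrary.

Let $w=\tau(V_u+\eps)$. Run the Markov chain $p$ from $x$, stopping at each visit to a point $y$ with probability $w(y)/(1+w(y))$. Let $q_x$ be the law of the stopping point. Since $w\ge\tau\eps$, this defines a kernel $q$. It satisfies
\begin{equation}\label{eq:resolvent}
\sum_yp(x,y)(q_y-q_x)=w(x)(q_x-\delta_x).
\end{equation}

\begin{claim}\label{cl:time}
$\D_q(\sqrt w\,\ph)\le\D_p(\ph)$.
\end{claim}

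\begin{proof}[Proof of the claim]
The operator $1+w-\hat p$ is positive and invertible; let $R$ be its inverse. Summing over all finite sequences $x=x_0,\dots,x_k=y$, we have
$$
q(x,y)=w(y)\sum\frac{\prod_{i=1}^kp(x_{i-1},x_i)}{\prod_{i=0}^k(1+w(x_i))},\qquad
R(x,y)=\sum\frac{\prod_{i=1}^k\hat p(x_{i-1},x_i)}{\prod_{i=0}^k(1+w(x_i))}.
$$
Pair each sequence with its reverse. The Cauchy--Schwarz inequality then gives $\hat q(x,y)\ge\sqrt{w(x)w(y)}\,R(x,y)$. Hence $\D_q(\sqrt w\,\ph)\le\langle w\ph,\ph\rangle-\langle Rw\ph,w\ph\rangle$. Since $R$ is positive,
\[
\langle Rw\ph,w\ph\rangle\ge2\langle w\ph,\ph\rangle-\langle R^{-1}\ph,\ph\rangle=\langle w\ph,\ph\rangle-\D_p(\ph).\qedhere
\]
\end{proof}

Let $b(x,\omega)$ be the fraction of the sum $V_u(x)$ contributed by those $y$ for which $\omega$ is exceptional for $u_x$ or for $u_y$. Set $b(x,\omega)=0$ if $V_u(x)=0$. By Lemma~\ref{lem:deform}(c), the average of $b(x,\cdot)$ is at most $\theta$. Let $\ell$ be the labeling given by Lemma~\ref{lem:label} for $q$ and $b$, and let $c$ be its cost. Using the test function $\sqrt w\,\ph$ and Claim~\ref{cl:time}, we get
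\begin{equation}\label{eq:cost}
\mu_\ph(wc)\le4\theta\mu_\ph(w)+72\,\theta^{-3}\D_p(\ph).
\end{equation}
Let $\sigma_x$ be the image of $q_x$ under $\ell$, a probability vector on $[x]_E\times\Omega$. Put $Q(x)=\sum_yp(x,y)\|\sigma_x-\sigma_y\|_2^2$.

\begin{claim}\label{cl:energy}
$\mu_\ph(Q)\le8\D_p(\ph)+4\mu_\ph(w)$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $F(x,y)=\|\sigma_y\|_2^2-\|\sigma_x\|_2^2$, so that $|F(x,y)|\le2\|\sigma_x-\sigma_y\|_2$. By \eqref{eq:resolvent},
$$
Q(x)=\sum_yp(x,y)F(x,y)+2w(x)\langle\sigma_x,\delta_{\ell(x)}-\sigma_x\rangle\le\sum_yp(x,y)F(x,y)+2w(x).
$$
Now \eqref{eq:parts} gives
\[
\mu_\ph(Q)\le\sqrt{8\D_p(\ph)\mu_\ph(Q)}+2\mu_\ph(w)\le\tfrac12\mu_\ph(Q)+4\D_p(\ph)+2\mu_\ph(w).\qedhere
\]
\end{proof}

Let $\kappa\colon[0,1]\to[1,N]$ equal $1$ on $[0,\frac12]$, equal $N$ on $[\frac34,1]$, and be linear in between. If a label $a$ has $\sigma_x(a)>\frac12$, call it the \emph{majority label} of $x$ and put $u'_x=H_a(u_x,\kappa(\sigma_x(a)))$. If there is no such label, put $u'_x=u_x$. Then $u'$ is a sparse kernel, and
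\begin{equation}\label{eq:lip}
\|u'_x-u'_y\|_1\le M\bigl(\|u_x-u_y\|_1+\|\sigma_x-\sigma_y\|_2\bigr).
\end{equation}
To see this, suppose first that $x$ and $y$ do not have distinct majority labels. Then the formula for $u'$ holds at both points with the same $a$, and Lemma~\ref{lem:deform}(b) applies. If they have distinct majority labels, and $a$ is that of $x$, then $\kappa(\sigma_y(a))=1$. So $\|u'_x-u_x\|_1\le16N\|\sigma_x-\sigma_y\|_2$. The same bound holds at $y$, and \eqref{eq:lip} follows.

Call $(x,y)$ \emph{good} if $\sigma_x(\ell(x))\ge\frac78$ and $\omega(x)$ is exceptional for neither $u_x$ nor $u_y$. For a good pair, either $\|\sigma_x-\sigma_y\|_2>\frac18$ or $u'_x=u'_y=\delta_{z(x)}$. In both cases $\|u'_x-u'_y\|_1\le16\|\sigma_x-\sigma_y\|_2$. The pairs that are not good contribute at most
$$V_u(x)\bigl(b(x,\omega(x))+8(1-\sigma_x(\ell(x)))\bigr)\le8V_u(x)c(x)$$
to the sum $V_u(x)$. Using \eqref{eq:lip} for these pairs, we obtain $V_{u'}\le2M^2(8V_uc+Q)$. Since $V_u\le w/\tau$, inequality \eqref{eq:cost} and Claim~\ref{cl:energy} give
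$$
\mu_\ph(V_{u'})\le(64M^2\theta+8M^2\tau)\,\mu_\ph(V_u+\eps)+C_1\D_p(\ph)
$$
with $C_1$ absolute. By the choice of $N$ and $\tau$, this proves \eqref{eq:contract}.
\end{proof}

\section{Structural Theorems}

\subsection{Sparse witnesses to amenability}
We now iterate the Hardy inequality. Amenability is used only to convert a symmetric matrix of norm at most $1$ into a kernel.

\begin{theorem}\label{thm:sparse}
If $E$ is summably amenable, then there are sparse kernels $u^j$ such that
$$\sum_j\|u^j_x-u^j_y\|_1^2<\infty\qquad\text{whenever }xEy.$$
\end{theorem}

\begin{proof}
Call a symmetric Borel map $A\colon E\to(0,\infty)$ a \emph{weight} if $\|A\|\le1$. All entries of a weight are at most $1$. The map $A_0(x,y)=\sum_{k:\,g_kx=y}2^{-k-1}$ is both a weight and a kernel.

Let $\eps_j=2^{-j-1}$, and let the kernels $\lambda^j$ witness summable amenability. After replacing $\lambda^j$ by $(1-\eps_j)\lambda^j+\eps_jA_0$, we may assume that it is positive on $E$. Then the numbers
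$$\beta_j(x,y)=\sum_z\min\{\lambda^j_x(z),\lambda^j_y(z)\}=1-\tfrac12\|\lambda^j_x-\lambda^j_y\|_1$$
satisfy $\prod_j\beta_j(x,y)>0$ for $xEy$.

Suppose that the weight $A_j$ has been defined. The Borel matrix $K=\sum_{k\ge0}(1-\eps_j)^kA_j^k$ is finite and positive on $E$, and $(1-\eps_j)A_jK\le K$ entrywise. Hence the matrix
$$
(x,y)\longmapsto(1-\eps_j)A_j(x,y)\sum_z\lambda^j_x(z)\frac{K(y,z)}{K(x,z)}
$$
has row sums at most $1$. Add the missing mass on the diagonal to obtain a kernel $p$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:lower}
\hat p(x,y)\ge(1-\eps_j)A_j(x,y)\sum_z\sqrt{\lambda^j_x(z)\lambda^j_y(z)}\ge(1-\eps_j)\beta_j(x,y)A_j(x,y).
\end{equation}
Let $u^j$ be given by Theorem~\ref{thm:hardy} for $p$ and $\eps_j$. Put $d_j(x,y)=\|u^j_x-u^j_y\|_1^2/C$, and define
$$A_{j+1}(x,y)=\frac{\hat p(x,y)\,(1+d_j(x,y))}{1+\eps_j}.$$
Since $2\hat p(x,y)\ph(x)\ph(y)\le\ph(x)^2p(x,y)+\ph(y)^2p(y,x)$, every test function satisfies
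$$
(1+\eps_j)\langle A_{j+1}\ph,\ph\rangle\le\langle\hat p\ph,\ph\rangle+\D_p(\ph)+\eps_j\|\ph\|^2=(1+\eps_j)\|\ph\|^2.
$$
So $A_{j+1}$ is a weight, and the recursion continues.

By \eqref{eq:lower}, for all $xEy$ and all $k$,
$$
1\ge A_k(x,y)\ge A_0(x,y)\prod_{j<k}\frac{1-\eps_j}{1+\eps_j}\,\beta_j(x,y)\,\bigl(1+d_j(x,y)\bigr).
$$
Thus $\prod_j(1+d_j(x,y))<\infty$, as required.
\end{proof}

\begin{corollary}\label{cor:four}
If $E$ is summably amenable, then there are Borel maps $s_j$ as in Theorem~\ref{thm:main}(1).
\end{corollary}

\begin{proof}
Let $s_j(x)$ be the least point with $u^j_x$-mass at least $\frac14$. If $B\subseteq[x]_E$ is finite and $j$ is large, then $\|u^j_x-u^j_y\|_1<\frac14$ for all $y\in B$. Hence $s_j(B)\subseteq\supp u^j_x$.
\end{proof}

\subsection{Hyperfiniteness}
We compose a sparse subsequence of the maps $s_j$ to obtain a subrelation of finite index, as in \cite{JKL} and \cite[Theorem 7.1]{CJMST}. Borel boundedness supplies the subsequence.

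\begin{proof}[Proof of Theorem~\ref{thm:amenable}]
A hyperfinite relation is amenable, as witnessed by the uniform measures on the classes of its finite approximations. It is Borel bounded by Lemma~\ref{lem:facts}(d).

Conversely, let $E$ be Borel bounded, and let $\lambda^j$ witness amenability. We first make the convergence summable (compare \cite[Proposition 3.12]{NV}). Let $\xi_0(x)(m)$ be the least $J$ such that $\|\lambda^j_x-\lambda^j_{g_kx}\|_1\le2^{-m}$ for all $j\ge J$ and $k\le m$. If $\psi_0$ is given by Borel boundedness for $\xi_0$, then the kernels $\tilde\lambda^m_x=\lambda_x^{\psi_0(x)(m)}$ witness summable amenability. So Corollary~\ref{cor:four} provides maps $s_j$.

Consider the finite sets
$$B(x,m)=\{s_{j_l}\cdots s_{j_1}(g_kx):k\le m,\ l\ge0,\ j_1<\dots<j_l\le m\}.$$
Let $\xi(x)(m)$ be the least $J$ such that $|s_j(B(x,m))|\le4$ for all $j\ge J$. Let $\psi$ be given by Borel boundedness for $\xi$; we may assume that $\psi(x)(m)>m$. Then $E$ is the increasing union of the relations
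$$E_h=\{(x,y)\in E:\psi(x)(m)=\psi(y)(m)\text{ for all }m\ge h\}.$$
By Lemma~\ref{lem:facts}(d), it suffices to show that each $E_h$ is hyperfinite.

Put $j_1(x)=h$ and $j_{l+1}(x)=\psi(x)(j_l(x))$. These functions are $E_h$-invariant and strictly increasing in $l$. Let $t_l(x)=s_{j_l(x)}\cdots s_{j_1(x)}(x)$, and define
$$xF_ly\iff t_l(x)=t_l(y)\text{ and }\psi(x)(m)=\psi(y)(m)\text{ for all }m\ge h.$$
The relations $F_l$ are smooth, increasing, and contained in $E_h$. So $F=\bigcup_lF_l$ is hyperfinite by Lemma~\ref{lem:facts}(b).

Let $B\subseteq[x]_{E_h}$ be finite. For large $l$ we have $t_l(B)\subseteq B(x,j_l(x))$ and $j_{l+1}(x)\ge\xi(x)(j_l(x))$, and therefore $|t_{l+1}(B)|\le4$. Thus each $E_h$-class contains at most four $F$-classes, and Lemma~\ref{lem:facts}(c) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
List the functions as $f_1,f_2,\dots$, adding identity maps if necessary. Let $\lambda^j_x$ be the image of the uniform measure on $\{0,\dots,2^j-1\}^j$ under $a\mapsto f_1^{a_1}\cdots f_j^{a_j}x$. By commutativity, $\|\lambda^j_x-\lambda^j_{f_ix}\|_1\le2^{1-j}$ for $j\ge i$. So $E$ is summably amenable, and we apply Corollary~\ref{cor:four} and Theorem~\ref{thm:amenable}.
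\end{proof}

For an action of a countable amenable group, the same proof works with right F{\o}lner sets $\Phi_j$ chosen so that $\sum_j|\Phi_j\gamma\mathbin\triangle\Phi_j|/|\Phi_j|<\infty$ for each group element $\gamma$.

\section{Marker Constructions}

\subsection{A local rule}
The remaining proofs run a local algorithm for $\Z^n$ on a coloring read off from the functions, a method used in \cite{SWY}. The algorithm separates parallel faces of cubes, as in \cite{GJ}.

Distances in $\Z^n$ are now measured by $\|\cdot\|_\infty$. A coloring of a subset of $\Z^n$ is \emph{$L$-proper} if distinct points within distance $L$ have different colors. If at least $(2L+1)^n$ colors are available, it extends greedily to all of $\Z^n$. We use Linial's theorem \cite{Linial}: on graphs of degree at most $\Delta$, a proper $k$-coloring can be converted into a proper $(\Delta+1)$-coloring by a deterministic local rule of radius $O_\Delta(\log^*k)$.

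\begin{lemma}\label{lem:local}
Given $n,r\ge1$, there is $L$ with the following property. For each $k\ge(2L+1)^n$ there are $T=O_{n,r}(\log^*k)$ and a map $\Theta$, from $k$-colorings of $[-T,T]^n$ to $[-L,L]^n$, such that
$$v\longmapsto v+\Theta\bigl(\chi(v+\cdot)\bigr)$$
takes at most $n+1$ values on $[-r,r]^n$, for every $L$-proper $k$-coloring $\chi$ of $[-T-r,T+r]^n$.
\end{lemma}

\begin{proof}
Let $l=4n(4r+1)10^n$ and $L=5l$. Extend $\chi$ to $\Z^n$, and use Linial's theorem to obtain an $L$-proper coloring with $(2L+1)^n$ colors. Going through these colors in order, build a maximal set of \emph{centers} with mutual distances greater than $l$.

Go through the colors again. Give each center $m$ the least radius $t(m)\in[l,2l]$ such that, for each earlier center $m'$ within distance $5l$ and each $i$, the numbers $m_i\pm t(m)$ differ from the numbers $m'_i\pm t(m')$ by more than $2r$. Such a radius exists, since there are at most $10^n$ such centers $m'$ and each excludes at most $4n(4r+1)$ values. The cubes $m+[-t(m),t(m)]^n$ cover $\Z^n$. Send each $v$ to the center of least color whose cube contains $v$. This procedure commutes with translations and has radius $O_{n,r}(\log^*k)$, so it defines $\Theta$.

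A cube that meets $[-r,r]^n$ without containing it has $m_i+t(m)$ or $m_i-t(m)$ in $[-r,r]$ for some $i$. Two such cubes have centers within $5l$, so they cannot share the same $i$. Hence there are at most $n$ of them. Of the cubes containing $[-r,r]^n$, only the one of least color can be used.
\end{proof}

\subsection{Borel asymptotic dimension}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
The implications (iii)$\Rightarrow$(ii) and (v)$\Rightarrow$(i) are trivial.

(ii)$\Rightarrow$(iv). Let $H$ be $\|v\|_\infty$-forward-independent with syndeticity $M$, and let $c(x)=\{a:\|a\|_1\le M,\ f^ax\in H\}$. This set is nonempty. If $a$ belonged to both $c(f^{v^-}x)$ and $c(f^{v^+}x)$, then $y=f^{a+v^-}x$ and $y'=f^{a+v^+}x$ would be distinct points of $H$ with $f^{v^+}y=f^{v^-}y'$, which is impossible.

(i)$\Rightarrow$(iv). Let $m$ be the dimension, and take $E_r$ for $r=(m+1)\|v\|_1$. Let $o(x)$ be the lexicographically least value of $\pi(x,\cdot)$ on $[x]_{E_r}$. Then $o$ is Borel with finite range, and $o(x)-o(y)=\pi(x,y)$ whenever $xE_ry$. Two of the points
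$$x_j=f^{(m+1-j)v^-+jv^+}x,\qquad0\le j\le m+1,$$
are $E_r$-related, so the sequence $(o(x_j))_j$ is not constant. Put $c(x)=(o(f^{(m-j)v^-+jv^+}x))_{0\le j\le m}$. Then $c(f^{v^-}x)=(o(x_0),\dots,o(x_m))$ differs from $c(f^{v^+}x)=(o(x_1),\dots,o(x_{m+1}))$.

Now assume (iv), and fix $r$. For any $L$, take the product $c$ of the maps in (iv) over $0<\|v\|_\infty\le L$. Regard it as a $k$-coloring with $k\ge(2L+1)^n$. For every $N$ and $x$, the coloring $\chi_x(e)=c(f^{N\one+e}x)$ of $[-N,\infty)^n$ is $L$-proper. If $f^ax=f^by$ with $b\le r\one$, and $v=a-b$, then
\begin{equation}\label{eq:shift}
f^{N\one+e}y=f^{N\one+v+e}x\quad\text{and}\quad\chi_y(e)=\chi_x(v+e)\qquad\text{for }\|e\|_\infty\le N-r.
\end{equation}

(iv)$\Rightarrow$(iii). Take $L=r$ and $N=kr+r$. Extend $\chi_x$ to $\Z^n$ and, going through the colors in order, build a maximal set $M_x$ with mutual distances greater than $r$. Whether a point lies in $M_x$ depends only on the colors within distance $kr$. So $H=\{x:0\in M_x\}$ is a well-defined Borel set, and in the situation of \eqref{eq:shift} we have $y\in H$ if and only if $v\in M_x$. It follows that $H$ is $r$-forward-independent. Since $M_x$ meets $[0,2r]^n$, it has syndeticity $2nr$.

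(iv)$\Rightarrow$(v). Take $L$, $T$ and $\Theta$ from Lemma~\ref{lem:local}, and let $N=T+L+r$. Define $s(x)=f^{N\one+\Theta(\chi_x)}x$. The fibers of $s$ form a smooth equivalence relation with uniformly bounded classes. If $\rho(x,y)\le r$ and $v=\pi(x,y)$, then \eqref{eq:shift} gives $s(y)=f^{N\one+v+\Theta(\chi_x(v+\cdot))}x$. So $s$ takes at most $n+1$ values on each ball of radius $r$, and $\asdim_B^*\le n$. Conversely, $a\mapsto f^ax$ embeds $(\N^n,\|\cdot\|_1)$ isometrically in $F(X)$, and $\N^n$ has asymptotic dimension $n$.
\end{proof}

\begin{remark}
For $n=1$ no syndeticity is needed in (ii) \cite{GH}, but for $n=2$ it is. Let $f_1$ and $f_2$ act on $[\N]^\N\times\mathbb R/\Z$ by the shift and by an irrational rotation. Choose an arc disjoint from its first $r$ rotates, and disjoint subarcs $J_0,J_1,\dots$ of it. Then $\{(x,t):t\in J_{\min x}\}$ is an $r$-forward-independent hitting set. Yet (iv) fails, since the shift graph has infinite Borel chromatic number \cite{KST}.
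\end{remark}

\subsection{One function with unbounded fibers}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
We first treat the free part. By the Luzin--Novikov theorem, $F(X)$ is an increasing union of Borel sets $Y_m$, $m\ge1$, such that $f_1$ is at most $m$-to-one on $Y_m$. Let $G_m$ be the graph on $F(X)$ with the edges $\{x,f_1x\}$ for $x\in Y_m$ and all edges $\{x,f_ix\}$ for $i\ge2$. It has bounded degree. By Lemma~\ref{lem:union}, it suffices to show that $\asdim_B(G_m)\le n$.

Fix $m$. For $a\in[-R,R]^n$, let $P_R(x,a)$ be the component of $x$ in the subgraph of $G_m$ induced on $\{y:\|\pi(x,y)-a\|_\infty\le R\}$.

\begin{claim}\label{cl:size}
$|P_R(x,0)|\le\exp(O(R^2))$, uniformly in $x$.
\end{claim}

\begin{proof}[Proof of the claim]
Let $B=\{0\}\times[0,2R]^{n-1}$ and $Z=\bigcup_{b\in B}f^b(Y_m)$. Each $f^b$ with $b\in B$ has fibers of size $e^{O(R)}$. Since $f_1f^b=f^bf_1$, the restriction of $f_1$ to $Z$ also has fibers of size $e^{O(R)}$. So the graph $G'$ with edges $\{z,f_1z\}$, $z\in Z$, has degree $e^{O(R)}$.

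For $y\in P_R(x,0)$, let $\bar y=f^by$, where $b\in B$ is given by $b_i=R-\pi(x,y)_i$ for $i\ge2$. This map has fibers of size $e^{O(R)}$. It collapses the $f_i$-edges for $i\ge2$, and it sends the $f_1$-edges of $G_m$ to edges of $G'$. Its image is therefore connected in $G'$, and $|\pi(x,\cdot)_1|\le R$ on the image. A simple path in $G'$ consists of forward steps followed by backward steps, so the image has diameter at most $4R$. The claim follows.
\end{proof}

A Borel graph of degree at most $\Delta$ has a proper Borel $(\Delta+1)$-coloring \cite{KST}. Applying this to a power of $G_m$ and using Claim~\ref{cl:size}, we get a Borel coloring $c$, with $\exp\exp(O(R^2))$ colors, that is injective on each $P_{2R}(x,0)$. For $a\in[-R,R]^n$, let $z(x,a)$ be the point of least color in $P_R(x,a)\subseteq P_{2R}(x,0)$, and put
$$\chi_x(a)=\bigl(c(z(x,a)),\ a-\pi(x,z(x,a))\bigr).$$
Each $\chi_x$ is injective, and the total number $k$ of possible values satisfies $\log^*k=o(R)$. Given $r$, we can therefore choose $R$ so large that Lemma~\ref{lem:local} applies with $T+L+r\le R$.

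Define $s(x)=z(x,\Theta(\chi_x))$. By Claim~\ref{cl:size}, the fibers of $s$ have uniformly bounded $G_m$-diameter. Let $y$ be within $G_m$-distance $r$ of $x$, and let $v=\pi(x,y)$. For $\|a\|_\infty\le R-r$ we have $P_R(y,a)=P_R(x,v+a)$. Hence $z(y,a)=z(x,v+a)$ and $\chi_y(a)=\chi_x(v+a)$. So $s(y)=z(x,v+\Theta(\chi_x(v+\cdot)))$, and $s$ takes at most $n+1$ values on the ball. This settles the free part.

In general, write $E=E_{f_1,\dots,f_n}$ and $\Lambda(x)=\{a-b:f^ax=f^bx\}$. We have $a-b\in\Lambda(x)$ if and only if $f^{a+e}x=f^{b+e}x$ for all sufficiently large $e\in\N^n$. So $\Lambda(x)$ is a subgroup of $\Z^n$ that depends only on $[x]_E$. There are countably many subgroups, so we may assume that $\Lambda(x)=\Lambda$ is constant.

Choose a maximal $I\subseteq\{1,\dots,n\}$ with $\Z^I\cap\Lambda=\{0\}$. The functions $f_i$, $i\in I$, act freely, so they generate a hyperfinite relation $E_I$. The subgroup $\Z^I+\Lambda$ has finite index, so it contains a positive multiple of $\one$. Thus there are $u\in\N^I$ and $w\ge\one$ with $w-u\in\Lambda$. The Borel set $X'=\{x:f^ux=f^wx\}$ is forward invariant and meets every $E$-class.

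For $x,y\in X'$ with $f^ax=f^by$, the coset of $a-b$ modulo $\Z^I+\Lambda$ defines a cocycle with finite range. If it vanishes at $(x,y)$, there are $a',b'\in\N^I$ with $f^{a'+e}x=f^{b'+e}y$ for all large $e$. Taking $e=jw$ gives $f^{a'+ju}x=f^{b'+ju}y$, so $xE_Iy$. Hence $E_I$ has finite index in $E$ on $X'$, and Lemma~\ref{lem:facts}(c) completes the proof.
\end{proof}

\begin{thebibliography}{CJMST23}
\bibitem[BILV26]{BILV} B. Bursics, A. Imolay-Kocsis, C. Lyons, and Z. Vidny\'anszky, \emph{Non-hypersmoothness of commuting functions and Borel cohomology}, arXiv:2612.04544.
\bibitem[BJ07]{BJ} C. M. Boykin and S. Jackson, \emph{Borel boundedness and the lattice rounding property}, Contemp. Math. \textbf{425} (2007), 113--126.
\bibitem[CJMST23]{CJMST} C. Conley, S. Jackson, A. Marks, B. Seward, and R. Tucker-Drob, \emph{Borel asymptotic dimension and hyperfinite equivalence relations}, Duke Math. J. \textbf{172} (2023), 3175--3226.
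\bibitem[DJK94]{DJK} R. Dougherty, S. Jackson, and A. S. Kechris, \emph{The structure of hyperfinite Borel equivalence relations}, Trans. Amer. Math. Soc. \textbf{341} (1994), 193--225.
\bibitem[Gal57]{Gale} D. Gale, \emph{A theorem on flows in networks}, Pacific J. Math. \textbf{7} (1957), 1073--1082.
\bibitem[GH24]{GH} J. Greb\'ik and C. Higgins, \emph{Complexity of finite Borel asymptotic dimension}, preprint, 2024.
\bibitem[GHZ26]{GHZ} S. Gao, X. Hu, and J. Zou, \emph{Borel graphs generated by commuting functions}, arXiv:2608.15422.
\bibitem[GJ15]{GJ} S. Gao and S. Jackson, \emph{Countable abelian group actions and hyperfinite equivalence relations}, Invent. Math. \textbf{201} (2015), 309--383.
\bibitem[HL87]{HL} R. Hardt and F.-H. Lin, \emph{Mappings minimizing the $L^p$ norm of the gradient}, Comm. Pure Appl. Math. \textbf{40} (1987), 555--588.
\bibitem[JKL02]{JKL} S. Jackson, A. S. Kechris, and A. Louveau, \emph{Countable Borel equivalence relations}, J. Math. Log. \textbf{2} (2002), 1--80.
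\bibitem[KM04]{KM} A. S. Kechris and B. D. Miller, \emph{Topics in Orbit Equivalence}, Lecture Notes in Math. 1852, Springer, 2004.
\bibitem[KST99]{KST} A. S. Kechris, S. Solecki, and S. Todorcevic, \emph{Borel chromatic numbers}, Adv. Math. \textbf{141} (1999), 1--44.
\bibitem[Lin92]{Linial} N. Linial, \emph{Locality in distributed graph algorithms}, SIAM J. Comput. \textbf{21} (1992), 193--201.
\bibitem[NV25]{NV} P. Naryshkin and A. Vaccaro, \emph{Hyper-u-amenability and hyperfiniteness of treeable equivalence relations}, arXiv:2507.07891.
\bibitem[Sch26]{Sch} S. Schneider, \emph{Borel combinatorics of $\N^\ell$-shift actions and hypersmooth equivalence relations}, arXiv:2611.20267.
\bibitem[SU84]{SU} R. Schoen and K. Uhlenbeck, \emph{Regularity of minimizing harmonic maps into the sphere}, Invent. Math. \textbf{78} (1984), 89--100.
\bibitem[SWY26]{SWY} F. Shinko, F. Weilacher, and J. Yu, \emph{Hyperfiniteness of bounded-to-one actions of commutative monoids}, arXiv:2608.18439.
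\bibitem[Tho09]{Thomas} S. Thomas, \emph{Martin's conjecture and strong ergodicity}, Arch. Math. Logic \textbf{48} (2009), 749--759.
\bibitem[Wan26]{Wang} R. Wang, \emph{Commuting maps and commutative monoid shifts above $E_1$}, arXiv:2612.00611.
\bibitem[WYZ26]{WYZ} J. Wang, J. Yu, and J. Zhu, \emph{Asymptotic dimension of commutative monoid actions}, arXiv:2609.26954.
\end{thebibliography}

\end{document}
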